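# Scalar curvature, hyperbolic volume, and the Stoker conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hyperbolic Stoker conjecture: a compact convex polyhedron in $\mathbb H^3$ is determined by its combinatorics and dihedral angles. We also show that smaller dihedral angles force larger volume. Both results follow from a sharp volume inequality under a lower scalar curvature bound. The same argument proves Schoen's volume conjecture for closed hyperbolic manifolds in every dimension.

## 1. Introduction

A central question about hyperbolic cone 3-manifolds is whether the cone angles determine the metric. Porti [Po] regenerates hyperbolic cone structures from Nil orbifolds, and extends them to all angles below $\pi$ using Kojima's global rigidity theorem. He also shows that local rigidity can fail for spherical cone manifolds with large angles. In the hyperbolic case, local rigidity holds for cone angles below $2\pi$ [HK, MM, Mo, We2]. Global rigidity is known for angles at most $\pi$ [Ko, We1].

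The classical case of the global problem is the double of a convex polyhedron, whose cone angles can lie anywhere in $(0,2\pi)$. This is the hyperbolic form of Stoker's 1968 conjecture [St]; see [Mo, CK]. The following was known.

- The conjecture holds for non-obtuse polyhedra (Andreev [An]) and for trivalent polyhedra (Rivin–Hodgson [RH]).
- It holds locally (Mazzeo–Montcouquiol [MM], Montcouquiol [Mo], Weiss [We2]).
- It would follow from a volume conjecture for quantum invariants (Belletti [Be]).
- The spherical version is false (Schlenker [Sl]). The Euclidean version, which concerns face angles, is due to Wang–Xie [WX].

All polyhedra below are compact and convex with nonempty interior. We write $\theta_e\in(0,\pi)$ for the interior dihedral angle at an edge $e$.

**Theorem A.** *Two combinatorially equivalent polyhedra in $\mathbb H^3$ with equal corresponding dihedral angles are congruent.*

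**Theorem B.** *Let $P,P'\subset\mathbb H^3$ be combinatorially equivalent polyhedra with $\theta_e(P)\le\theta_e(P')$ for every $e$. Then $\operatorname{Vol}P\ge\operatorname{Vol}P'$, with equality only if they are congruent.*

Thus global rigidity holds among doubles of polyhedra for all cone angles below $2\pi$. We do not treat general cone manifolds.

The proofs use the following comparison theorem. Write $|A|_1$ for the sum of the singular values of a linear map, and put $\operatorname{Scal}^-=\max(-\operatorname{Scal},0)$. The mean curvature $H$ is normalized to be $n-1$ for the Euclidean unit ball. Throughout, $n\ge3$.

**Theorem C.** *Let $M$ be a Riemannian manifold diffeomorphic to the closed $n$-ball. Let $X$ be an $n$-dimensional Hadamard manifold with sectional curvature at most $-1$ on a bounded open set $\Omega$. Let $\varphi:\partial M\to X\setminus\Omega$ be smooth. Suppose that for every $y\in\Omega$ the map $\nu_y=\log_y\varphi/|\log_y\varphi|$ has degree $\pm1$ and satisfies $|d\nu_y|_1\le H$. Then*
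$$\operatorname{Vol}\Omega\le\int_M\Big(\frac{\operatorname{Scal}^-}{n(n-1)}\Big)^{n/2}.$$

The same analysis applies to closed manifolds.

**Theorem D.** *Let $(N,h)$ be a closed connected $n$-manifold with sectional curvature at most $-1$. Every smooth metric $g$ on $N$ satisfies*
$$\operatorname{Vol}(N,h)\le\int_N\Big(\frac{\operatorname{Scal}_g^-}{n(n-1)}\Big)^{n/2}d\mathrm{vol}_g .$$
*If $h$ is hyperbolic and $\operatorname{Scal}_g\ge-n(n-1)$, then $\operatorname{Vol}(N,g)\ge\operatorname{Vol}(N,h)$, with equality only if $g$ is isometric to $h$.*

The last assertion is Schoen's conjecture [Sc]; see [CJ] for a recent account. It was known near $h$ [BCG1], under a Ricci lower bound [BCG2], and for $n=3$ by Perelman's work (see [AST]). A bound with a dimensional constant, in terms of simplicial volume, is announced in [OA].

**Method.** We minimize $\int|df|_1$ over maps $f:M\to X$. For each $y\in\Omega$, an index argument gives a solution of a Dirac equation with potential $\log_yf$. Minimality cancels the leading term of its Weitzenböck formula. The next term shows that almost every $y$ has a preimage at which scalar curvature bounds the Jacobian of $f$. The minimizer is only of bounded variation, so the main difficulty is to exclude concentration on its singular set. For polyhedra, the target is a convex hypersurface of Minkowski space containing $P'$.

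The functional $\int|df|_1$ was studied on surfaces in [TV, BMS]. The localization follows Witten [Wi]. Dirac boundary conditions of the kind used here appear in [CZ, WXY, Br], and smoothing of polyhedra for such problems appears in [Br, Bi]. The non-concentration argument uses an inequality of Serre [Se]. The passage from volume to congruence is Belletti's [Be].

## 2. Minimizing sequences

We write $|A|$ and $\langle A,B\rangle$ for the Hilbert–Schmidt norm and product, and $(a\otimes b)v=\langle b,v\rangle a$. If $A$ has singular values $\lambda_i$, put $\sigma_2(A)=\sum_{i<j}\lambda_i\lambda_j$. A *contraction* is a linear map of operator norm at most $1$.

For a map between Euclidean $n$-spaces, write $A=S_AU$, where $S_A=(AA^*)^{1/2}$ and $U$ is an isometry. For every linear map $B$ and every contraction $R$,
$$|BA|_1\le\tfrac12\big(|BS_A^{1/2}|^2+|A|_1\big),\qquad |S_A^{1/2}(U-R)|^2\le2\big(|A|_1-\langle R,A\rangle\big).\tag{1}$$
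The first inequality follows from $|B_1B_2|_1\le|B_1||B_2|$. The second follows by expanding the square.

### 2.1. The main proposition

Let $M,X,\Omega$ be as in the first two sentences of Theorem C, and let $\mathbf n$ be the outward normal of $M$. Put $E(f)=\int|df|_1$. Consider Lipschitz maps $f_j:M\to X$ with $E(f_j)$ bounded and images in a fixed compact set. After passing to a subsequence:

- $f_j\to f$ almost everywhere, where $f$ has bounded variation in a global chart of $X$.
- The push-forwards of $|df_j|_1\,dx$ under $x\mapsto(x,f_j(x),df_j/|df_j|_1)$ converge weakly to a finite measure $\mu$. It lives on triples $(x,z,A)$ with $A:T_xM\to T_zX$ and $|A|_1=1$.
- The push-forwards of boundary area under $x\mapsto(x,f_j(x))$ converge weakly to a measure $\beta$ on $\partial M\times X$.

Fix $q>n$. Let $Y(x,z)$ be a finite sum of products of smooth functions of $z$ with $W^{1,q}$ vector fields on $M$. The divergence theorem for $Y(x,f_j(x))$ gives, in the limit,
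$$\int_M(\operatorname{div}_xY)(x,f(x))\,dx+\int\operatorname{tr}(d_zY\circ A)\,d\mu=\int\langle Y,\mathbf n\rangle\,d\beta.\tag{2}$$

We call $(f,\mu,\beta)$ *admissible* if it has two further properties.

First, for every smooth vector field $V$ on $X$ and every smooth $\eta\ge0$ on $M$,
$$\int\eta\operatorname{tr}(S_A\nabla V)\,d\mu\le\int_M|\nabla\eta|\,|V(f)|\,dx+\int\eta\,|V|\,d\beta.\tag{3}$$
By approximation, (3) then holds for $0\le\eta\in W^{1,q}$.

Second, for each $y\in\Omega$ there is a smooth map $\nu$ of degree $\pm1$ from $\partial M$ to the unit sphere of $T_yX$ satisfying one of the following.

- **(I)** $|d\nu|_1\le H$, and $\log_yz=|\log_yz|\,\nu(x)$ on the support of $\beta$.
- **(II)** $\nu$ extends smoothly to a collar of $\partial M$, on which $\langle\nu,\log_yf\rangle\ge1$ almost everywhere.

Differentiability of $f$ will always mean approximate differentiability in the $L^1$ sense. It holds almost everywhere [AFP, Theorem 3.83]. At such points, $f(x)$ denotes the approximate limit.

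**Proposition 1.** *If $(f,\mu,\beta)$ is admissible, then almost every $y\in\Omega$ equals $f(x)$ for some interior differentiability point $x$ with*
$$2\sigma_2(df_x)\le-\operatorname{Scal}(x).\tag{4}$$

We prove this in Sections 3–5. By the arithmetic–geometric mean inequality, (4) implies
$$|\det df_x|\le\big(\operatorname{Scal}^-(x)/n(n-1)\big)^{n/2}.\tag{5}$$
The differentiability set is a countable union of measurable sets on which $f$ is Lipschitz [Fe, 3.1.8], so the area formula applies to it.

### 2.2. Proof of Theorem C

Let $W(x,z)\in T_zX$ be a locally finite sum of terms $\eta(x)V(z)$, with $\eta$ Lipschitz and $V$ smooth. For a Lipschitz map $F$, put $F_s(x)=\exp_{F(x)}(-sW(x,F(x)))$. After parallel transport, the Jacobi equation gives
$$dF_s=(I-s\nabla_zW)\,dF-s\,d_xW+O\big(s^2(|dF|+|d_xW|)\big).$$
By (1), for small $s>0$,
$$|dF_s|_1\le|dF|_1-s\operatorname{tr}(S_{dF}\nabla_zW)+s|d_xW|_1+Cs^2(|dF|+|d_xW|).\tag{6}$$
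Here $C$ depends only on bounds for $W$, $\nabla_zW$ and the curvature of $X$.

Choose a minimizing sequence $f_j$ for $E$ among Lipschitz maps with boundary values $\varphi$. Projection onto a large closed ball does not increase $E$, so we may assume the images are uniformly bounded. If $\eta\ge0$ is Lipschitz and vanishes on $\partial M$, then (6) with $W=\eta V$ gives
$$\int_M\eta\operatorname{tr}(S_{df_j}\nabla V)\le\int_M|\nabla\eta||V(f_j)|+\frac{E(f_j)-\inf E}{s}+Cs\Big(1+\int_M|\nabla\eta|\Big).\tag{7}$$
The constant is independent of $j$, and depends on $\eta$ only through $\sup\eta$.

For a general smooth $\eta\ge0$, apply (7) to $\eta\min(1,k\operatorname{dist}(\cdot,\partial M))$ and let $k\to\infty$. This adds $\int_{\partial M}\eta|V(f_j)|$ on the right, and the last term remains $O(s)$. Letting $j\to\infty$ and then $s\to0$ gives (3).

Condition (I) holds with $\nu=\nu_y$. Proposition 1, inequality (5) and the area formula prove the theorem. ∎

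### 2.3. Proof of Theorem D

Let $X=(\widetilde N,h)$, with distance $d$ and deck group $\Gamma$. Consider $\Gamma$-equivariant Lipschitz maps $F:(\widetilde N,g)\to X$, and put $E(F)=\int_N|dF|_1\,d\mathrm{vol}_g$. Set $p=n/(n-1)$.

**Lemma 2.** *There are a minimizing sequence $f_j$ and a constant $K$ with $d(x,f_j(x))\le K$ for all $x,j$.*

*Proof.* Let $E(F)\le\inf E+1$. Put $\rho(x)=d(x,F(x))$, which is a function on $N$. Constants below do not depend on $F$.

Take a ball $B\subset\widetilde N$ containing a fundamental domain and its translates by a finite set of generators $\gamma_i$. Integration along segments in a chart gives $\iint_{B\times B}d(F(x),F(x'))\le C$. Hence $\int_Bd(F,z_0)\le C$ for some $z_0$. Equivariance then gives $d(z_0,\gamma_iz_0)\le C$ for all $i$. Such points $z_0$ form a compact set, because $\Gamma$ fixes no point at infinity. Therefore $\int_N\rho\le C$, and $m(k)=\operatorname{Vol}_g\{\rho>k\}$ satisfies $m(k)\le C/k$.

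Let $F^k(x)$ be the projection of $F(x)$ onto the closed ball $\overline B(x,k)$. This projection is 2-Lipschitz in the centre. Where $\rho>k$, its derivative in the projected point has operator norm at most $\sinh k/\sinh\rho\le e^{k-\rho}$. Since $|\nabla\rho|\le|dF|_1+C$,
$$E(F)-E(F^k)\ge\int_{\{\rho>k\}}(1-e^{k-\rho})|\nabla\rho|-Cm(k).$$

Fix a large $k_0$. If $E(F^k)<E(F)$ for some $k\in[k_0,k_0+1]$, replace $F$ by $F^k$.

Otherwise, apply the Sobolev inequality to $\Theta(\rho-k)$, where $\Theta(s)=s_+-1+e^{-s_+}$. This function vanishes on at least half the volume of $N$, and $\Theta(l)\ge l^2/3$ for $0<l\le1$. We obtain
$$m(k+l)\le Cl^{-2p}m(k)^p\qquad(k_0\le k\le k_0+1,\ 0<l\le1).$$
Thus $m_i=m(k_0+1-2^{-i})$ satisfies $m_{i+1}\le C4^{pi}m_i^p$. If $k_0$ is large enough, independently of $F$, this forces $m_i\to0$. So $\rho\le k_0+1$ already. ∎

Pass to a subsequence converging almost everywhere on $\widetilde N$ to an equivariant map $f$. Let $\Omega\subset X$ be an open ball containing a fundamental domain. Let $M$ be a concentric closed $h$-ball, equipped with the metric $g$. Choose it so large that a collar of $\partial M$ has distance at least $K+1$ from $\Omega$. Since $\log_y$ is 1-Lipschitz, (II) holds with $\nu(x)=\log_yx/|\log_yx|$.

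For $\eta$ vanishing on $\partial M$ and extended by zero, apply (6) to the equivariant field
$$W(x,z)=\sum_{\gamma\in\Gamma}\eta(\gamma^{-1}x)(\gamma_*V)(z).$$
Use the triangle inequality on $|d_xW|_1$, integrate over a fundamental domain, and unfold the sum. The result is (7), and (3) follows as before.

By Proposition 1 and equivariance, the map induced by $f$ on $N$ takes the points satisfying (5) onto almost all of $N$. The area formula gives the integral inequality.

Suppose now that $h$ is hyperbolic, $\operatorname{Scal}_g\ge-n(n-1)$, and the volumes agree. Then $\operatorname{Scal}_g\equiv-n(n-1)$, and $g$ minimizes $\int|\operatorname{Scal}|^{n/2}$. Its first variation gives $\operatorname{Ric}_g=-(n-1)g$. By [BCG2], a metric on $N$ with $\operatorname{Ric}\ge-(n-1)g$ and the hyperbolic volume is isometric to $h$. ∎

## 3. The Dirac inequality

We begin the proof of Proposition 1. Fix $y\in\Omega$ and its map $\nu$.

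For small $\varepsilon>0$, divide all lengths in both $M$ and $X$ by $\varepsilon$. Replace $\mu$ by $\varepsilon^{-n}\mu$ and $\beta$ by $\varepsilon^{1-n}\beta$. Then (2), (3) and (I) are unchanged.

**In Sections 3–5 we use the rescaled metrics unless stated otherwise. The symbol $\operatorname{Scal}$ still denotes the original scalar curvature.** Constants in $\lesssim$ and $O(\cdot)$ may depend on $y$, but not on $\varepsilon$.

Put
$$G(z)=\log_yz,\qquad r=|G|,\qquad\omega=G/r,$$
with $\omega$ an arbitrary unit vector when $r=0$. In integrals over $M$, these are evaluated at $z=f(x)$. On all relevant sets, $r\lesssim1/\varepsilon$.

With $\|\eta\|_{1,1}=\int_M(|\eta|+|\nabla\eta|)$, the Sobolev and trace inequalities hold uniformly in $\varepsilon$:
$$\|\eta\|_{L^p(M)}+\|\eta\|_{L^1(\partial M)}\lesssim\|\eta\|_{1,1},\qquad p=\tfrac n{n-1}.\tag{8}$$

### 3.1. A solution of the Dirac equation

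Choose a global orthonormal frame $e_i$ on $M$. In this frame $\mathbf n:\partial M\to S^{n-1}$ has degree $\pm1$. By Hopf's theorem, we can identify $T_yX$ isometrically with $\mathbb R^n$ so that $\nu$ is homotopic to $\mathbf n$.

On the trivial bundle $\Lambda^*\mathbb R^n$, put $c(v)=v\wedge{}-\iota_v$ and $\hat c(v)=v\wedge{}+\iota_v$. The operators $c(v)$ are skew with square $-|v|^2$. The operators $\hat c(v)$ are symmetric with square $|v|^2$. The two families anticommute. Use the spin connection and its Dirac operator,
$$\nabla=d+\tfrac14\sum_{i,j}\langle\nabla e_i,e_j\rangle c(e_i)c(e_j),\qquad D=\sum_ic(e_i)\nabla_{e_i}.$$
For constant $a\in\mathbb R^n$, the operator $\hat c(a)$ is parallel. The Lichnerowicz formula reads $D^2=\nabla^*\nabla+\varepsilon^2\operatorname{Scal}/4$.

**Lemma 3.** *There is an even form $\psi\in W^{1,q}$ with $\int_M|\psi|^2=1$ and*
$$D\psi+\hat c(G(f))\psi=0\ \text{ in }M,\qquad c(\mathbf n)\psi=\hat c(\nu)\psi\ \text{ on }\partial M.$$

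*Proof.* The boundary condition is $\chi\psi=\psi$, where $\chi=\hat c(\nu)c(\mathbf n)$. This is a symmetric involution preserving parity. It anticommutes with $c(\mathbf n)c(v)$ for $v$ tangent to $\partial M$. Hence the condition is elliptic for every unit field $\nu$ [BB].

The resulting operator from even $W^{1,2}$ forms to odd $L^2$ forms is Fredholm. Its index is unchanged by bounded zeroth-order terms and by homotopies of $\nu$. For $\nu=\mathbf n$ the condition is $\iota_{\mathbf n}\psi=0$, and $D$ differs from $d+d^*$ by a zeroth-order term. So the index is the Euler characteristic of $M$, which is $1$.

Thus there is a nonzero solution. Since the potential is bounded, the elliptic $L^s$ estimates give $\psi\in W^{1,q}$ by iteration. ∎

Put $u=|\psi|$, $w=u^2$ and $\kappa=u\,|\nabla(\psi/u)|$, so that $|\nabla\psi|^2=|\nabla u|^2+\kappa^2$. Define $J,R:T_xM\to\mathbb R^n$ by
$$\langle Jv,a\rangle=\langle c(v)\psi,\hat c(a)\psi\rangle,\qquad J=wR.$$
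Set $\kappa=0$ and $R=0$ where $\psi=0$. Then $R$ is a contraction, and $w|\nabla R|\lesssim u\kappa$ where $\psi\neq0$. On the boundary,
$$J\mathbf n=w\nu,\qquad J^*\nu=w\mathbf n.$$

For constant $a$, the Dirac equation gives
$$\operatorname{div}(J^*a)=2\langle D\psi,\hat c(a)\psi\rangle=-2w\langle G,a\rangle.\tag{9}$$
Put $Z=R^*G$. We have $|D\psi|=ru$ and $D\psi=c(\nabla u)\psi/u+O(\kappa)$. Pairing the latter with $c(e_i)\psi$, and also taking its norm, gives
$$\nabla w=-2wZ+O(u\kappa),\qquad 0\le(r-|Z|)w\lesssim u\kappa\tag{10}$$
almost everywhere on $M$.

In case (II), the boundary is negligible:
$$\int_{\partial M}w=O(\varepsilon^k)\quad\text{for every }k.\tag{11}$$
To see this, fix a cutoff $0\le\eta\le1$ supported in the collar and equal to $1$ on $\partial M$. In the collar, $|\nabla\eta|+|d\nu|\lesssim\varepsilon$ and $\langle\nu,G\rangle\ge1/\varepsilon$. Integrating $\operatorname{div}(\eta^kJ^*\nu)$ and using (9) gives
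$$\int_{\partial M}w+\frac2\varepsilon\int_M\eta^kw\le C_k\varepsilon\int_M\eta^{k-1}w.$$
Induction on $k$ proves (11).

### 3.2. The excess

Identify $T_zX$ with $T_yX$ by radial parallel transport. Let $T=dG_z$ and $V_0=\nabla(r^2/2)$. On triples $(x,z,A)$, define
$$\tau=1-\langle S_A\omega,\omega\rangle\in[0,1],\qquad \Xi=\varepsilon^{-2}\big(\operatorname{tr}(S_A\nabla V_0)-\langle R,TA\rangle\big).$$

**Lemma 4.** *On the support of $\mu$ we have $\Xi\gtrsim r^2\tau$. For bounded $r$, we have $\Xi\ge(\frac12-o(1))r^2\tau$ uniformly as $\varepsilon\to0$. For $r>0$,*
$$|TA-\omega\otimes R^*\omega|\lesssim\sqrt\Xi/r.\tag{12}$$

*Proof.* Both $T$ and $\nabla V_0$ fix $\omega$ and preserve $\omega^\perp$. Choose $s_0>0$ so that $\Omega$ contains the ball about $y$ of original radius $s_0$, and put $s=\varepsilon r$. The Hessian and Rauch comparison theorems give $\nabla V_0\ge a$ and $\|T\|\le b$ on $\omega^\perp$, where
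$$(a,b)=\begin{cases}(s\coth s,\ s/\sinh s),&s\le s_0,\\ (1,\ s_0/\sinh s_0),&s>s_0.\end{cases}$$
Since $\operatorname{tr}S_A=1$, inequality (1) gives $\langle R,TA\rangle\le|TA|_1\le1-\frac12(1-b^2)\tau$. Hence
$$\varepsilon^2\Xi\ge\big(a-1+\tfrac12(1-b^2)\big)\tau.$$
The coefficient is $s^2/2+O(s^4)$ near $0$, and is $\gtrsim s^2$ on bounded intervals. This proves the first two claims.

The map $R'=T^*R$ is a contraction, and $1-\langle R',A\rangle\le\varepsilon^2\Xi$. So (1) gives $|A-S_AR'|\le\varepsilon\sqrt{2\Xi}$. Also $|S_A-\omega\otimes\omega|^2\le2\tau$ and $R'^*\omega=R^*\omega$. The left side of (12) is therefore $\lesssim\varepsilon\sqrt\Xi+\sqrt\tau\lesssim\sqrt\Xi/r$. ∎

**Lemma 5.** *As $\varepsilon\to0$,*
$$\varepsilon^{-2}\int_M\kappa^2+\int w\,\Xi\,d\mu\le-\frac14\int_M\operatorname{Scal}\,w+o(1).\tag{13}$$

*Proof.* The integrated Lichnerowicz formula is
$$\int_Mr^2w=\int_M\Big(|\nabla u|^2+\kappa^2+\frac{\varepsilon^2}4\operatorname{Scal}\,w\Big)+\frac12\int_{\partial M}\big(Hw-\langle J,d\nu\rangle\big).\tag{14}$$
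To check the boundary term, note that integration by parts gives $-\sum_\alpha\langle c(\mathbf n)c(e_\alpha)\nabla_\alpha\psi,\psi\rangle$, where $e_\alpha$ is an orthonormal tangent frame. Differentiate $\chi\psi=\psi$ and use that $\chi$ anticommutes with $c(\mathbf n)c(e_\alpha)$. The term becomes
$$-\tfrac12\sum_\alpha\langle c(\mathbf n)c(e_\alpha)(\nabla_\alpha\chi)\psi,\psi\rangle.$$
Substituting $\nabla_\alpha\chi=\hat c(\partial_\alpha\nu)c(\mathbf n)+\hat c(\nu)c(\nabla_\alpha\mathbf n)$ gives the stated expression. The formula for $\int|D\psi|^2$ extends from smooth sections to $W^{1,2}$ by density.

Apply (2) to $Y=J^*G$, using (9), and apply (3) to $\eta=w$ and $V=V_0$:
$$\int w\langle R,TA\rangle\,d\mu=2\int_Mr^2w+\int w\langle\nu,G\rangle\,d\beta,$$
$$\int w\operatorname{tr}(S_A\nabla V_0)\,d\mu\le2\int_Mru|\nabla u|+\int wr\,d\beta.$$
Subtracting, and using $2ru|\nabla u|\le|\nabla u|^2+r^2w$, we obtain
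$$\varepsilon^2\int w\,\Xi\,d\mu\le\int_M\big(|\nabla u|^2-r^2w\big)+\int w\big(r-\langle\nu,G\rangle\big)\,d\beta.$$
Now insert (14). In case (I) the $\beta$-integral vanishes, and $\langle J,d\nu\rangle\le w|d\nu|_1\le wH$. In case (II) both boundary terms are $o(\varepsilon^2)$ by (11). ∎

In particular, $\|\kappa\|_{L^2}\lesssim\varepsilon$ and $\int w\,\Xi\,d\mu\lesssim1$.

## 4. Non-concentration

The projection of the original measure $\mu$ to $X$ is finite, so it has finite density at almost every point. For almost every $y$, the rescaled measures therefore satisfy
$$\mu\{r\le1\}\lesssim1.\tag{15}$$

**Lemma 6.** *If (15) holds, then*
$$\|w\|_{1,1}+\int_M(1+r)(w+w^p)\lesssim1.$$

We use Serre's inequality [Se, Theorem 2.3]. Let $B$ be a bounded, compactly supported field of positive semidefinite symmetric matrices on $\mathbb R^n$. If its row-wise divergence is a finite measure, then
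$$\int_{\mathbb R^n}(\det B)^{1/(n-1)}\le C_n\|\operatorname{Div}B\|^{p},\tag{16}$$
where the norm is total mass.

*Proof of Lemma 6.* Put $\mathcal I=\int_M(1+r)w$. Then $1\le\mathcal I\lesssim1/\varepsilon$, and (10) gives $\|w\|_{1,1}\lesssim\mathcal I$. We will bound $\mathcal I$ by a smaller power of itself.

**Step 1: a trace inequality.** For $\rho\ge1$, let $V=V_0/\sqrt{1+r^2/\rho^2}$. Then $|V|\le\rho$ and $\nabla V\ge(1+r^2/\rho^2)^{-3/2}I$. By (3) and (8),
$$\int_{\{r\le\rho\}}\eta\,d\mu\lesssim\rho\,\|\eta\|_{1,1}\qquad(0\le\eta\in W^{1,q}).\tag{17}$$
Summing over dyadic $\rho$ gives $\int w(1+r)^{-2}d\mu\lesssim\mathcal I$. By Cauchy–Schwarz,
$$\int\frac{w\sqrt\Xi}{1+r}\,d\mu\lesssim\mathcal I^{1/2}.\tag{18}$$

**Step 2: reduction to $r\le1$.** Choose a smooth $b\ge0$ with $b(r)=r$ near $0$ and $b(r)=1$ for $r\ge1$. Apply (2) to $Y=J^*(b(r)\omega)$. By (9), $\operatorname{div}_xY=-2wrb(r)$. The boundary integral is nonnegative in case (I) and is $o(1)$ in case (II).

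For $r\ge1$, the derivative of $G\mapsto\omega$ has operator norm $1/r$ and annihilates $\omega$. By (12), the $\mu$-integrand there is $O(w\sqrt\Xi/r^2)$. For $r\le1$ it is $O(w)$. Using (18), and then Hölder's inequality with (15) and (17), we get
$$\mathcal I\lesssim\mathcal I^{1/2}+\int_{\{r\le1\}}w\,d\mu\lesssim\mathcal I^{1/2}+\|w^p\|_{1,1}^{1/p}.\tag{19}$$

**Step 3: a tensor with small divergence.** Define
$$B(x,z)=\frac{w}{\sqrt{1+r^2}}\big(|Z|^2I-Z\otimes Z\big),\qquad Z=R(x)^*G(z).$$
This tensor on $T_xM$ is symmetric and positive semidefinite. Its coefficients $wR_{ai}R_{bj}$ are $C^1$ functions of $\psi$, homogeneous of degree two. So (2) applies to $Y=B\xi$ for every smooth vector field $\xi$ on $M$. There are three terms to estimate.

*The $x$-divergence.* Since $BZ=0$, the main term of $\nabla w$ in (10) drops out. Hence $|\operatorname{div}_xB|\lesssim ru\kappa$ at $z=f(x)$. Its integral is $O(1)$, because $r\lesssim1/\varepsilon$ and $\|\kappa\|_{L^2}\lesssim\varepsilon$.

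*The $\mu$-term.* Its integrand is $\sum_i\langle\partial_GB[TAe_i]\,\xi,e_i\rangle$. If we replace $TA$ by $\omega\otimes R^*\omega$, it becomes $\langle(\partial_rB)\xi,R^*\omega\rangle$. This vanishes, because $B$ annihilates $R^*\omega$ along the entire ray $G=r\omega$. Since $|\partial_GB|\lesssim wr/(1+r)$, estimates (12) and (18) bound the integral by $C\mathcal I^{1/2}\|\xi\|_\infty$.

*The boundary term.* In case (I), $wZ=wr\mathbf n$, so $B\mathbf n=0$. In case (II) the term is $o(1)\|\xi\|_\infty$ by (11).

Put $B'(x)=B(x,f(x))+\mathcal I^{-1/2}wI$. Since $\|w\|_{1,1}\lesssim\mathcal I$, these estimates and (8) show that
$$\Big|\int_M\langle B',\nabla\xi\rangle\Big|\lesssim\mathcal I^{1/2}\|\xi\|_\infty$$
for all smooth $\xi$, with no boundary condition on $\xi$.

Dilating a fixed chart identifies $M$ with a Euclidean ball of radius $1/\varepsilon$. The metric is uniformly equivalent to the Euclidean one, and its Christoffel symbols are $O(\varepsilon)$. Their contribution above is at most $C\varepsilon\|B'\|_{L^1}\|\xi\|_\infty$, and $\varepsilon\|B'\|_{L^1}\lesssim\varepsilon\mathcal I\lesssim1$. Thus the extension by zero of $B'^{ij}\sqrt{\det g}$ has Euclidean divergence of mass $O(\mathcal I^{1/2})$.

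One eigenvalue of $B'$ is $\mathcal I^{-1/2}w$. The other $n-1$ are at least $w|Z|^2/\sqrt{1+r^2}$. So (16) gives
$$\int_M\frac{w^p|Z|^2}{\sqrt{1+r^2}}\lesssim\mathcal I^{\frac{n+1}{2(n-1)}}.\tag{20}$$

**Step 4: conclusion.** Considering separately $|Z|\ge r/2$ and $|Z|<r/2$, we obtain from (10)
$$(1+r)w+|\nabla w|\lesssim w+\frac{w|Z|^2}{\sqrt{1+r^2}}+u\kappa.$$
Put $\mathcal J=\int_M\big((1+r)w^p+|\nabla w^p|\big)$, which is finite. Multiplying by $w^{p-1}$ and using (20) gives
$$\mathcal J\lesssim\mathcal I^{\frac{n+1}{2(n-1)}}+\int_Mw^p+\Big(\int_Mw^{2p-1}\Big)^{1/2}.$$
By (8), $\int w^{p^2}\lesssim\mathcal J^p$. Jensen's inequality for the probability measure $w\,dx$ then gives
$$\int_M w^s\lesssim\mathcal J^{p(s-1)/(p^2-1)}\qquad(1\le s\le p^2).$$
So each of the last two terms in the bound for $\mathcal J$ is $O(\mathcal J^{p/(p+1)})$. It follows that $\mathcal J\lesssim\mathcal I^{(n+1)/(2(n-1))}$.

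Now (19) gives $\mathcal I\lesssim\mathcal I^{(n+1)/(2n)}$. The exponent is less than $1$, so $\mathcal I$ and $\mathcal J$ are bounded. ∎

## 5. Proof of Proposition 1

### 5.1. Localization at preimages

In this paragraph and the next we use the original metrics. By [Fe, 3.1.8 and 3.2.2] and the area formula, $M$ has a Borel partition $E_0,E_1,\dots$ with the following properties. For $k\ge1$, the map $f$ is bi-Lipschitz on $E_k$, and each point of $E_k$ is an interior differentiability point with invertible derivative. The measure $f_*(\mathrm{vol}|_{E_0})$ is singular.

Put $\lambda_k=f_*(\mathrm{vol}|_{E_k})$. By differentiation of measures, almost every $y\in\Omega$ satisfies (15) and the following conditions:

- $\lambda_0$ has density zero at $y$;
- $\lambda_k$ has density zero at $y$ whenever $k\ge1$ and $y\notin f(E_k)$;
- the density of $\sum_{k>m}\lambda_k$ at $y$ tends to zero as $m\to\infty$.

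Fix such a $y$. For each $k\ge1$ with $y\in f(E_k)$, let $x_k\in E_k$ be its preimage.

Return to the rescaled metrics. The three conditions and the bi-Lipschitz property imply the following. For any $\rho,\delta>0$, there are finitely many of the $x_k$ and a radius $\rho'$ such that
$$\limsup_{\varepsilon\to0}\operatorname{Vol}\Big(\{x:r(f(x))\le\rho\}\setminus\bigcup B(x_k,\rho')\Big)\le\delta.\tag{21}$$

Use rescaled normal coordinates about each $x_k$. By Lemma 6, $w$ and $J$ are bounded in $W^{1,1}$. Choose a sequence $\varepsilon\to0$ along which they converge in $L^1_{\rm loc}(\mathbb R^n)$ and almost everywhere, in each of these charts. Let $m_k$ be the integral of the limit of $w$ in the $k$-th chart.

Lemma 6 gives $\int_{\{r>\rho\}}w\,dx\lesssim1/\rho$, and $\int_Ew\lesssim\operatorname{Vol}(E)^{1/n}$ for every measurable $E\subset M$. With (21), this shows that no mass is lost:
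$$\sum_km_k=1,\qquad\int_M\operatorname{Scal}\,w\longrightarrow\sum_km_k\operatorname{Scal}(x_k).\tag{22}$$
In particular, at least one preimage $x_k$ exists.

### 5.2. The limit at one preimage

Fix $k$ with $m_k>0$. Write $L=df_{x_k}=SU$, with $S$ positive definite. In the chart, $G(f(x))\to Lx$ in $L^1_{\rm loc}$, and almost everywhere along a subsequence. Denote the limits of $w$ and $J$ by $w_\infty$ and $J_\infty$.

**Strong convergence.** By Hölder's inequality,
$$\int_Erw\le\Big(\int_M rw^p\Big)^{1/p}\Big(\int_Er\Big)^{1/n}.$$
Since $r$ converges in $L^1_{\rm loc}$, Lemma 6 shows that $rw$ is locally uniformly integrable. By (10), $\nabla w\to-2J_\infty^*Lx$ in $L^1_{\rm loc}$. In particular $|\nabla w_\infty|\le2|Lx|\,w_\infty$. As $m_k>0$, the function $w_\infty$ is positive and locally Lipschitz.

It follows that $R\to R_\infty=J_\infty/w_\infty$ almost everywhere. Since $\nabla J=R\otimes\nabla w+O(u\kappa)$, we also have $\nabla J\to R_\infty\otimes\nabla w_\infty$ in $L^1_{\rm loc}$. Hence $R_\infty$ is a constant contraction, and both $w$ and $J$ converge in $W^{1,1}_{\rm loc}$. By (17), for every smooth compactly supported $\eta\ge0$ and every $\rho$,
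$$\int_{\{r\le\rho\}}\eta\,\big(|w-w_\infty|+|J-J_\infty|\big)\,d\mu\longrightarrow0.\tag{23}$$

**The limit of $\mu$.** Fix $x_0\in\mathbb R^n$ and $s>0$, and put $\ell=(2|L|+1)s$. Let $d$ be the distance in $X$ from $\exp_y(Lx_0)$. Choose a smooth convex function $b$ that vanishes on $[0,\ell]$ and has $b'=1$ on $[2\ell,\infty)$.

The field $V=b(d)\nabla d$ satisfies $\nabla V\ge0$ everywhere, and $\nabla V\ge\frac12 I$ where $d\ge4\ell$. Also $|V(f)|\to0$ in $L^1(B(x_0,2s))$. So (3), with a cutoff supported in this ball, gives
$$\mu\{x\in B(x_0,s),\ d\ge4\ell\}\longrightarrow0.$$

Over compact sets of $x$, no mass therefore escapes to $r=\infty$, and the mass is bounded by (17). A subsequence converges, in the variables $(x,G,A)$, to a measure $\mu_\infty$. Since $x_0$ and $s$ were arbitrary, $\mu_\infty$ is supported on $\{G=Lx\}$.

For bounded $r$ we have $T\to I$. Applying (2) to $Y=\eta(x)G_a\partial_i$ and passing to the limit gives
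$$\int\eta(x)\,A\,d\mu_\infty=L\int\eta\,dx\qquad(\eta\in C_c^\infty(\mathbb R^n)).\tag{24}$$

**Identification of $R_\infty$.** We have $0\le w-\langle J,TA\rangle\le\varepsilon^2w\,\Xi$. By (13) and (23), $\langle R_\infty,A\rangle=1$ holds $\mu_\infty$-almost everywhere. For $\eta\ge0$, equation (24) gives
$$|L|_1\int\eta\,dx\le\int\eta\,d\mu_\infty=\langle R_\infty,L\rangle\int\eta\,dx.$$
Since $L$ is invertible, (1) implies $R_\infty=U$. Applying (1) to $A$ then gives $A=S_AU$ almost everywhere. Hence
$$\int\eta\,S_A\,d\mu_\infty=S\int\eta\,dx.\tag{25}$$

**The Gaussian.** We now have $\nabla w_\infty=-2w_\infty U^*SUx$, so $w_\infty$ is a multiple of $e^{-\langle SUx,Ux\rangle}$. Under the probability measure $w_\infty\,dx/m_k$, the vector $Lx$ is centred with covariance $S/2$.

Recall that $r^2\tau=|G|^2\operatorname{tr}S_A-\langle S_AG,G\rangle$. By Lemma 4, (23) and (25),
$$\begin{aligned}\lim_{\rho\to\infty}\liminf_{\varepsilon\to0}\int_{\{x\in B(x_k,\rho)\}}w\,\Xi\,d\mu&\ge\frac12\int_{\mathbb R^n}w_\infty\big(|Lx|^2\operatorname{tr}S-\langle SLx,Lx\rangle\big)\,dx\\&=\frac{m_k}4\big((\operatorname{tr}S)^2-\operatorname{tr}S^2\big)\\&=\frac{m_k}2\,\sigma_2(L).\end{aligned}$$

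### 5.3. Conclusion

Take a diagonal subsequence. Balls of fixed rescaled radius about finitely many distinct $x_k$ are eventually disjoint, and $\Xi\ge0$. So (13) and (22) give
$$\frac12\sum_km_k\,\sigma_2(df_{x_k})\le-\frac14\sum_km_k\operatorname{Scal}(x_k).$$
Since $\sum m_k=1$, some $x_k$ satisfies (4). This proves Proposition 1, and with it Theorems C and D. ∎

## 6. Polyhedra

### 6.1. Allowing a small boundary error

**Lemma 7.** *Let $M\subset\mathbb H^3$ be a smooth domain diffeomorphic to a closed ball, with $\|v\|_{L^4(\partial M)}^2\le C_M\|v\|_{W^{1,2}(M)}^2$ for all $v$. Assume the hypotheses of Theorem C, with the boundary inequality weakened to $|d\nu_y|_1\le H+Q$. Here $Q$ is smooth and independent of $y$. If $\delta=C_M\|Q\|_{L^2(\partial M)}\le1$, then*
$$\operatorname{Vol}\Omega\le(1+\delta/3)^{3/2}\operatorname{Vol}M.$$

*Proof.* The quadratic form $4\int_M|\nabla v|^2-\int_{\partial M}Qv^2$ has first eigenvalue $\lambda\ge-\delta$. Its first eigenfunction $v$ is smooth and positive on $M$, with $-4\Delta v=\lambda v$ and $4\partial_{\mathbf n}v=Qv$.

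Multiply the metric by $v^4$. The mean curvature becomes $v^{-2}(H+Q)$, and $|d\nu_y|_1$ is multiplied by $v^{-2}$. The scalar curvature becomes $v^{-4}(2\lambda-6)$, and the volume element is multiplied by $v^6$. Now apply Theorem C. ∎

From now on, $P$ and $P'$ are as in Theorem B.

### 6.2. The target

Use the hyperboloid model in $\mathbb R^{3,1}$, with $z=(\bar z,z_0)$ and $\langle z,z\rangle=|\bar z|^2-z_0^2$. Assume $(0,1)\in\operatorname{int}P'$. Put
$$\mathcal K=\{\bar m/m_0:m\in P'\},\qquad\Omega_0=\{\bar m:m\in\operatorname{int}P'\}.$$
Thus $\mathcal K$ is $P'$ in the Klein model. Define
$$F(\bar z)=\max_{k\in\mathcal K}\Big(k\cdot\bar z+\sqrt{1-|k|^2}\Big).$$
The expression is uniformly concave in $k$. So its maximizer is unique, equals $\nabla F(\bar z)$, and is Lipschitz in $\bar z$. The function $F$ is convex, with $\sup|\nabla F|<1$.

The graph of $F$ is spacelike, with induced metric $h=|d\bar z|^2-dF^2$ on $\mathbb R^3$. Over $\Omega_0$ the graph is the hyperboloid. Hence $(\Omega_0,h)$ is isometric to $\operatorname{int}P'$.

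**Lemma 8.**

(a) *The function $\varrho=(|\bar z|^2-F^2+1)^{1/2}$ is well defined, vanishes on $\Omega_0$, and is 1-Lipschitz for $h$.*

(b) *For every open $\Omega\Subset\Omega_0$ and $\delta>0$, there is a smooth Hadamard metric $h'$ on $\mathbb R^3$ that is $(1+\delta)$-bi-Lipschitz to $h$ and has curvature at most $-1$ on $\Omega$.*

*Proof.* (a) At a point $z$ of the graph, the future unit normal is the point $m\in P'$ with Klein coordinate $\nabla F(\bar z)$. The definition of $F$ gives $\langle z,m\rangle=-1$. So $z-m$ is tangent to the graph, and its squared length is $\langle z,z\rangle+1=\varrho^2$. Finally,
$$\tfrac12d(\varrho^2)=\langle z,dz\rangle=\langle z-m,dz\rangle,$$
which gives $|d\varrho|_h\le1$.

(b) Mollify $F$. The resulting functions are smooth, convex and uniformly spacelike. Their graphs are complete, and have nonpositive curvature by the Gauss equation in Minkowski space. Their metrics converge to $h$ uniformly on $\mathbb R^3$, and smoothly on $\overline\Omega$. Multiplying by constants tending to $1$ gives the curvature bound on $\Omega$. ∎

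### 6.3. The boundary map

A *normal* of $P'$ at $m\in\partial P'$ is a unit spacelike vector $\xi$ with $\langle\xi,\cdot\rangle\le0$ on $P'$ and $\langle\xi,m\rangle=0$. Every normal satisfies
$$\xi_0=\max_{k\in\mathcal K}k\cdot\bar\xi,\tag{26}$$
and $\xi_0$ is bounded below by a positive constant.

Let $P_a$ be the closed $a$-neighbourhood of $P$. Its boundary is $C^{1,1}$, with mean curvature $H\ge0$ almost everywhere.

**Lemma 9.** *Let $\delta>0$. For all sufficiently small $a$, there is a Lipschitz map $\xi$ from $\partial P_a$ to the set of normals of $P'$ with the following properties. The map $\bar\xi$ has winding number $\pm1$ about $0$, the derivative $d\xi$ has spacelike image almost everywhere, and*
$$\big\|(|d\xi|_1-H)_+\big\|_{L^2(\partial P_a)}<\delta.$$
*Here $|d\xi|_1$ is computed with the Minkowski form.*

*Proof.* Let $\operatorname{pr}:\partial P_a\to\partial P$ be the nearest-point projection. It divides $\partial P_a$ into pieces over the faces, edges and vertices. We first define a map $\xi^0$ over the faces and edges.

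Over a face, let $\xi^0$ be the normal of the corresponding face of $P'$.

The piece over an edge $e$ is a tube sector with metric $\cosh^2a\,dl^2+\sinh^2a\,d\vartheta^2$, where $0\le\vartheta\le\pi-\theta_e(P)$. The normals along the corresponding edge of $P'$ form an arc of length $\pi-\theta_e(P')\le\pi-\theta_e(P)$. Let $\xi^0$ traverse this arc at constant speed in $\vartheta$, matching its values over the two adjacent faces. Then
$$|d\xi^0|_1\le1/\sinh a\le\coth a+\tanh a=H.$$

Next we contract $\xi^0$ near the vertices. The normals at a vertex $v'$ of $P'$ form a convex polygon in the unit sphere of $T_{v'}\mathbb H^3$. Its Euclidean convex hull misses $0$. Normalize the point of this hull nearest to $0$, and call the result $c_{v'}$. It belongs to the polygon, and the whole polygon lies within distance $\pi/2$ of it. Therefore the spherical contractions
$$C_s(\zeta)=\exp_{c_{v'}}(s\log_{c_{v'}}\zeta),\qquad0\le s\le1,$$
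preserve the polygon and are 1-Lipschitz.

Let $d$ be the distance to the vertex set of $P$. For small $b>0$, define a function $s$ on $\partial P$ by $s=0$ for $d\le b^2$, by $s=1$ for $d\ge b$, and by linear interpolation in $\log d$ between them.

Over the $b$-neighbourhood of a vertex, put $\xi=C_{s\circ\operatorname{pr}}(\xi^0)$, using the corresponding vertex $v'$. Over the vertex itself put $\xi=c_{v'}$. Elsewhere put $\xi=\xi^0$. This map is Lipschitz, and
$$(|d\xi|_1-H)_+\le C|d(s\circ\operatorname{pr})|,\qquad\int_{\partial P_a}|d(s\circ\operatorname{pr})|^2\le\frac C{|\log b|}+C_b\,a.$$
The two terms on the right come from the faces and the edges respectively. Choose $b$ small, and then $a$ small.

For the winding number, let $\iota:\partial P\to\partial\mathcal K$ be a homeomorphism realizing the combinatorial equivalence. The vector $\xi(x)$ is a normal either at $\iota(\operatorname{pr}x)$, or at $\iota(v)$ for a vertex $v$ within distance $b$ of $\operatorname{pr}x$. For small $b$, equation (26) therefore gives $\bar\xi(x)\cdot\iota(\operatorname{pr}x)>0$. Hence $\bar\xi$ is homotopic to $\iota\circ\operatorname{pr}$ in $\mathbb R^3\setminus\{0\}$, and has winding number $\pm1$. ∎

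### 6.4. The volume inequality

Fix an open set $\Omega\Subset\Omega_0$ and a small $\delta>0$. Take $a<\delta$ and $\xi$ as in Lemma 9. For a map $\varphi$ from a surface into $\{\varrho>0\}\subset(\mathbb R^3,h)$, put
$$W(\varphi)=|d\varphi|_1/\varrho(\varphi).$$
We claim that
$$W(t\bar\xi)\longrightarrow|d\xi|_1\quad\text{in }L^2(\partial P_a)\quad\text{as }t\to\infty.\tag{27}$$

By (26), $t\xi_0\le F(t\bar\xi)\le t\xi_0+1$. Hence $\varrho(t\bar\xi)/t\to1$ uniformly.

Let $x$ be a differentiability point of $\xi$, and let $k\in\mathcal K$ be any limit point of $\nabla F(t\bar\xi(x))$. Then $k\cdot\bar\xi(x)=\xi_0(x)$. By (26), the function $\xi_0-k\cdot\bar\xi$ is nonnegative on $\partial P_a$. It vanishes at $x$, so $d\xi_0=k\cdot d\bar\xi$ there. Consequently
$$t^{-2}(t\bar\xi)^*h\longrightarrow|d\bar\xi|^2-d\xi_0^2$$
almost everywhere and boundedly. This proves (27).

Fix $t$ so large that $\|(W(t\bar\xi)-H)_+\|_{L^2}<2\delta$, and that $t\bar\xi$ has winding number $\pm1$ about every point of $\Omega_0$.

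Write $\partial P_a$ as a radial graph over $S^2$, about a fixed interior point of $P$. Approximate its graph function smoothly in $C^1\cap W^{2,2}$, and approximate $t\bar\xi$ smoothly in $C^0\cap W^{1,2}$. Both $H$ and $W$ then converge in $L^2$. We obtain a smooth ball $M$ and a smooth map $\varphi:\partial M\to\{\varrho>0\}$ with the same winding numbers, such that
$$\operatorname{Vol}M\le\operatorname{Vol}P+C\delta,\qquad\|(W(\varphi)-H)_+\|_{L^2(\partial M)}<3\delta.$$
These domains are uniformly bi-Lipschitz to a fixed ball. So the constants $C_M$ of Lemma 7 are bounded independently of $\delta$.

Now take $X=(\mathbb R^3,h')$ from Lemma 8(b), with bi-Lipschitz constant $1+\delta'$. For $y\in\Omega$, the map $\nu_y$ has degree $\pm1$. Since $\log_y$ is 1-Lipschitz, Lemma 8(a) gives
$$|d\nu_y|_1\le\frac{|d\varphi|_{1,h'}}{d_{h'}(y,\varphi)}\le(1+\delta')^2\,W(\varphi).$$
For sufficiently small $\delta'<\delta$, the right side is at most $H+Q$ for some smooth $Q$ with $\|Q\|_{L^2}<4\delta$. Lemma 7 yields
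$$\operatorname{Vol}_h\Omega\le(1+C\delta)(\operatorname{Vol}P+C\delta).$$
Let $\delta\to0$, and then let $\Omega$ exhaust $\Omega_0$. We conclude that
$$\operatorname{Vol}P'\le\operatorname{Vol}P.\tag{28}$$

### 6.5. Proofs of Theorems A and B

We use the local parametrization theorem [Mo, We2]. Every polyhedron $P$ belongs to a smooth family $P(\theta)$ of the same combinatorial type, whose angle vectors $\theta$ fill a neighbourhood of $\theta(P)$. Along this family, Schläfli's formula gives
$$\frac{\partial\operatorname{Vol}}{\partial\theta_e}=-\frac{\ell_e}2,$$
where $\ell_e$ is the length of $e$.

*Proof of Theorem A.* Suppose $\theta(P)=\theta(P')$. Applying (28) in both directions gives $\operatorname{Vol}P(\theta)=\operatorname{Vol}P'(\theta)$ for all nearby $\theta$. By Schläfli's formula, corresponding edges of $P$ and $P'$ have equal length.

It remains to see that edge lengths and dihedral angles determine the polyhedron. This is Stoker's argument [St]; see also [Be, CK]. Label each incident vertex–face pair by the sign of the difference between its face angles in $P$ and $P'$.

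Corresponding faces are convex hyperbolic polygons with equal sides. Corresponding polygons of normals at vertices are convex spherical polygons with equal sides $\pi-\theta_e$, and their angles are the supplements of the face angles. By Cauchy's polygon lemma, around each face and each vertex the labels either all vanish or change sign at least four times.

The vertex–face incidence graph is simple and planar. Cauchy's combinatorial lemma therefore forces every label to vanish. Corresponding faces are thus congruent and meet at equal dihedral angles, so $P$ and $P'$ are congruent. ∎

*Proof of Theorem B.* The inequality is (28). Suppose the volumes are equal and $\theta_e(P)<\theta_e(P')$ for some $e$. Increase this angle of $P$ slightly, keeping the others fixed. Schläfli's formula makes the volume strictly smaller, which contradicts (28). So all angles agree, and Theorem A applies. ∎
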